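\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Ks}{K^{\rm sep}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\td}{tr.deg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Unlikely intersections in characteristic $p$]
{Frobenius descent and Masser's conjecture\\ on unlikely intersections in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p$, the Zilber--Pink conjecture fails for varieties defined over a finite field. For curves in a torus, Masser conjectured a substitute.

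We prove his conjecture and sharpen it to a necessary and sufficient condition, valid for curves in any semiabelian variety which comes from $\Fb$. We also prove its analogue for subvarieties of any dimension, and show that the anomalous locus of a subvariety is closed in characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section*{\bf Introduction}

Let $G$ be a semiabelian variety over $\Fb$, for instance the torus $\Gm^n$, and let $\K$ be an algebraically closed field containing $\Fb$. Denote by $G^{[r]}$ the union of the algebraic subgroups of $G$ of codimension $\geq r$.

A subvariety $V$ of $G$ defined over $\K$ is not expected to meet a subgroup of codimension $>\dim V$. One can ask when $V\cap G^{[\dim V+1]}$ is nevertheless Zariski dense in $V$. In characteristic $0$, according to the conjectures of B.~Zilber \cite{Zi} and R.~Pink \cite{Pi}, this happens only if $V$ lies in a proper algebraic subgroup. In characteristic $p$ there are other exceptions, because all the points of $G(\Fb)$ are torsion.

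D.~Masser \cite{Mas} conjectured in 2014 that a curve $X\subset\Gm^n$ meets $(\Gm^n)^{[2]}$ in a finite set, provided that any two independent monomials are algebraically independent over $\F_p$ on $X$. He verified this for $n=3$ and for certain lines in higher dimension. To our knowledge the general case has remained open.

We prove it here, together with its analogue for $V$ of any dimension (Corollary \ref{masser}). For curves we determine all the exceptions, in every $G$ (Theorem \ref{main}): \emph{if $X$ lies in no proper algebraic subgroup, then $X\cap G^{[2]}$ is infinite if and only if the image of $X$ in some quotient of $G$ of dimension $\geq2$ is a curve defined over $\Fb$.} An example shows that the corresponding criterion is false for surfaces.

The method is in the same spirit as the work of G.~Cohen and J.-P.~Conze \cite{CC} on non-mixing configurations. They split a relation between monomials into homogeneous components, according to the exponents modulo $p$. If there are several components, a derivation gives new information. If there is only one, they extract a $p$-th root and start again. (For $S$-unit equations, see also the earlier paper \cite{DM}.) In Section \ref{sec2} we apply a similar alternative to the fields generated by the equations of a subgroup, and obtain an inequality of Ax--Schanuel type. Section \ref{sec3} deduces the results on intersections.

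The problem is described in Section \ref{sec1}. The standard facts that we use on $p$-bases and group schemes are collected in an appendix.

\section{\bf Unlikely intersections in characteristic $p$}\label{sec1}

\subsection{\bf The setting}

\

{\it Notations}

The prime $p$ is fixed. Subvarieties are closed and geometrically irreducible. For a morphism $\pi$, we write $\pi(V)$ for the Zariski closure of the image. The \emph{locus} of a point over a field is the smallest closed set defined over this field which contains the point.

A \emph{quotient} of a semiabelian variety $G$ is a surjective homomorphism $\pi:G\to\overline G$ onto a semiabelian variety. If $G$ is defined over an algebraically closed field $k$, so are all its connected algebraic subgroups. We take the quotients over $k$.

We write $G^{[r]}+G(k)$ for the union of the translates, by points of $G(k)$, of the subgroups of codimension $\geq r$. For $k=\Fb$ this is just $G^{[r]}$.

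\medskip
{\it The case of characteristic $0$}

For comparison, here is the known result for curves. It is not used in the proofs.

\begin{thm}[\cite{Mau} for tori, \cite{HP} for abelian varieties, \cite{BKS}]\label{char0}
Let $X$ be a curve in a semiabelian variety $G$, both defined over $\overline\Q$. If $X$ lies in no proper algebraic subgroup, then $X\cap G^{[2]}$ is finite.
\end{thm}

For tori, E.~Bombieri, D.~Masser and U.~Zannier \cite{BMZ2} extended it to complex curves, by means of their structure theorem for anomalous subvarieties \cite{BMZ1}. The latter rests on a theorem of J.~Ax (cf.~\cite{Ax}) and says that finitely many subtori account for all the intersections which are of positive and abnormally large dimension.

\subsection{\bf What changes in characteristic $p$}

\

{\it Example: constant quotients}

Let $t\in\K$ be transcendental over $\F_p$. The line $\{(x,1-x,x+t)\}$ lies in no proper algebraic subgroup of $\Gm^3$, but it meets $(\Gm^3)^{[2]}$ at every $x\in\Fb\setminus\{0,1\}$. So Theorem \ref{char0} fails. The reason is that the projection $(x,1-x)$ is defined over $\F_p$.

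\medskip
{\it Example: graphs of Frobenius}

The surface $\{(x,1-x,y,1-y)\}$ contains the curves $y=x^{p^j}$. Each of them lies in a subtorus of codimension $2$, and these subtori are all distinct. So the finiteness assertion of \cite{BMZ1} fails as well.

\medskip
{\it Masser's hypothesis}

For a subvariety $V\subset\Gm^n$ defined over $\K$, consider the condition:

\smallskip
(M) \emph{any $\dim V+1$ monomials with linearly independent exponents restrict to functions on $V$ which are algebraically independent over $\F_p$.}
\smallskip

For curves, this is the hypothesis of the conjecture of \cite{Mas}. It excludes the first example. It also excludes the curves $X\times\{(t,1-t)\}$, which arise in problems of Mordell--Lang type. Theorem \ref{main} will cover these too.

\section{\bf Formal subgroups and Frobenius descent}\label{sec2}

\subsection{\bf Preliminary notations and results}

\

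{\it Notations}: In this section $F$ is a separably closed field of characteristic $p$ with a finite $p$-basis $t=(t_1,\dots,t_m)$. The field of \emph{constants} $C=\bigcap_jF^{p^j}$ is algebraically closed. Let $\tau:F\to F[[T_1,\dots,T_m]]$ be the Taylor expansion with respect to $t$ (see the appendix).

Let $G$ be a smooth connected commutative algebraic group over $C$, and let $x\in G(F)$. We put
$$\delta(x)=\tau(x)-x .$$
This is a point of the formal group of $G$ with values in $F[[T]]$. We say that $x$ \emph{generates} $G$ if it lies in no coset $c+G'$ with $c\in G(C)$ and $G'$ a proper algebraic subgroup.

We fix a smooth formal subgroup $\cH$ of $G$ over $C$ which contains $\delta(x)$. We also fix a finitely generated extension $L\subset F$ of $C$, such that $t_1,\dots,t_m\in L$ and $x\in G(L)$. Put $d=\td(L/C)$.

Let $H_j$ be the $j$-th Frobenius kernel of $\cH$. Let $x_j$ be the image of $x$ in $G_j=G/H_j$, and
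$$K_j=L^{p^j}(x_j),\qquad j\geq0 .$$
For example, if $\cH$ is the formal group of a subtorus of $\Gm^n$, then $K_j$ is generated over $L^{p^j}$ by the values at $x$ of the monomials defining the subtorus. Only their exponents modulo $p^j$ matter.

\begin{lem}\label{tower}
a) We have $K_j\subset F^{p^j}$ and $K_j^p\subset K_{j+1}\subset K_j$.

b) We have $K_{j+1}=K_j^p\,K_{j+i}$ for every $i\geq1$.

c) Put $[K_{j+1}:K_j^p]=p^{s_j}$. The sequence $(s_j)$ is nondecreasing, and its limit $s$ satisfies $s\leq d-m$.
\end{lem}

\begin{proof}
a) Modulo $I_j=(T_1^{p^j},\dots,T_m^{p^j})$, the point $\delta(x)$ is killed by $\Fr^j$, so it lies in $H_j$. Hence $\tau(x_j)\equiv x_j$ modulo $I_j$, which means that $x_j$ is rational over $F^{p^j}$. The other two inclusions hold because $x_{j+1}$ is an image of $x_j$, and because the Frobenius morphism of $G_j$ factors through $G_{j+1}$.

b) An intermediate field of $K_j/K_j^p$ is determined by the span of its differentials in $\Omega_{K_j/C}$. For $K_j^pK_{j+i}=K_j^p(x_{j+i})$, this span is generated by the pull-backs by $x_{j+i}$ of the invariant forms of $G_{j+i}$. Pulled back to $G_j$, the latter are the invariant forms vanishing on
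$$\Lie(H_{j+i}/H_j)=\Lie(\cH/H_j).$$
This space does not depend on $i\geq1$.

c) The integer $s_j$ is the dimension of the span of $dK_{j+1}$ in $\Omega_{K_j/C}$. By b), the map $\Omega_{K_{j+1}/C}\otimes K_j\to\Omega_{K_j/C}$ sends the span of $dK_{j+2}$ onto it. Hence $s_j\leq s_{j+1}$.

Since $[K_j:K_j^p]=p^d$, we have $[L:K_j]=p^{jd-s_0-\dots-s_{j-1}}$. By a), the $p^{jm}$ monomials $t^\alpha$, $0\leq\alpha_l<p^j$, are linearly independent over $K_j$. So $s_0+\dots+s_{j-1}\leq j(d-m)$ for every $j$.
\end{proof}

{\it Homogeneous components}

Choose $j_0$ such that $s_j=s$ for $j\geq j_0$, and put
$$E=K_{j_0},\qquad E_i=K_{j_0+i}.$$
By Lemma \ref{tower}, we have $[E_i:E^{p^i}]=p^{is}$ and $\bigcap_iE_i=C$. Let $\Omega_i\subset\Omega_{E/C}$ be the set of finite sums $\sum f\,dg$ with $f,g\in E_i$.

\begin{lem}\label{homog}
a) If $f\in E$ and $f^p\in E_{i+1}$, then $f\in E_i$.

b) The $C$-vector space $\Omega_\infty=\bigcap_{i\geq1}\Omega_i$ has dimension at most $s$.
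\end{lem}

\begin{proof}
By Lemma \ref{tower} b), there are $y_1,\dots,y_s\in E_{i+1}$ which are $p$-independent in $E$. Comparing degrees, we get
\begin{equation}\label{comp}
E_{i+1}=E^{p^{i+1}}(y_1,\dots,y_s)=\bigoplus_{\alpha\in\{0,\dots,p-1\}^s}E_i^p\,y^\alpha .
\end{equation}

a) Write $f^p=\sum_\alpha g_\alpha^p\,y^\alpha$ with $g_\alpha\in E_i$. The $y^\alpha$ are linearly independent over $E^p$. So only the component $\alpha=0$ occurs, and $f=g_0$.

b) By (\ref{comp}), the forms $dy_1,\dots,dy_s$ span $\Omega_{i+1}$ over $E_{i+1}$. They are linearly independent over $E$. Therefore a family in $\Omega_{i+1}$ which is linearly dependent over $E$ is already so over $E_{i+1}$.

Take a maximal $E$-independent family $\omega_1,\dots,\omega_{s'}$ in $\Omega_\infty$. Then $s'\leq s$. Each $\omega\in\Omega_\infty$ is uniquely of the form $\sum c_l\omega_l$ with $c_l\in E$. By the previous remark the $c_l$ lie in every $E_i$, hence in $C$.
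\end{proof}

{\it Extraction of roots}

If a monomial has derivative zero, it is a $p$-th power. The next lemma is the analogue for algebraic groups. It goes back to J.-P.~Serre's study of maximal morphisms \cite{Se}; we include a proof.

\begin{lem}\label{roots}
Let $A$ be a smooth connected commutative group over $C$, generated by $z\in A(E)$. There are a purely inseparable isogeny $\psi:A'\to A$ and a point $z'\in A'(E)$ such that $\psi(z')=z$ and $z'^*\omega\neq0$ for every nonzero invariant form $\omega$ on $A'$.
\end{lem}

\begin{proof}
Let $Y$ be a variety with function field $E$. For $N$ large, the rational map $Y^{2N}\to A$, $(y_l)\mapsto\sum_l(-1)^lz(y_l)$, is dominant. If $z$ lifts to $A'(E)$, this map factors through $A'$. So $\deg\psi$ is at most the degree of the algebraic closure of $C(A)$ in $C(Y^{2N})$, which is finite. Choose a lift $(\psi,z')$ with $\deg\psi$ maximal.

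The space $W$ of invariant forms $\omega$ with $z'^*\omega=0$ is stable under the Cartier operator. Hence $W^\perp$ is the Lie algebra of a subgroup scheme $R\subset\ker\Fr$. The invariant forms of $A'/R$ pull back into $W$. So the image of $z'$ in $A'/R$ has differential zero, and is rational over $E^p$. The $p$-th roots of its coordinates give a point $z''\in(A'/R)^{(1/p)}(E)$.

The Frobenius morphism of $A'$ factors through an isogeny $A'/R\to A'^{(p)}$ of degree $p^{\dim W}$. Its twist $(A'/R)^{(1/p)}\to A'$ sends $z''$ to $z'$. By maximality, $W=0$.
\end{proof}

\subsection{\bf An inequality of Ax--Schanuel type}

\

We can now prove the analogue of the theorem of Ax \cite{Ax}. A result of this kind in characteristic $p$ is due to P.~Kowalski \cite{Ko}, for formal maps which are suitable limits of algebraic ones. The following form, over an abstract field, is the one we need.

\begin{thm}\label{ax}
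Let $F,C,G,x,L$ be as above, and let $\cH$ be a formal subgroup over $C$ containing $\delta(x)$. There is a connected algebraic subgroup $G'$ over $C$ such that $x\in G'+G(C)$ and
$$\dim G'\leq\dim\cH+\td(L/C)-m .$$
\end{thm}

\begin{proof}
Let $V$ be the locus of $x$ over $C$, and $G'$ the subgroup generated by $V-V$. Subtracting a point of $V(C)$ from $x$ does not change $\delta(x)$. So we may assume that $x$ lies in $G'$ and generates it. As $F[[T]]$ is reduced, $\delta(x)$ lies in $(\cH\cap G')_{\rm red}$, which is smooth. We are reduced to the case where $G=G'$ and $\cH$ is smooth. Put $r=\dim G-\dim\cH$. By Lemma \ref{tower} c), it suffices to show that $r\leq s$.

Apply Lemma \ref{roots} to $A=G_{j_0}$ and $z=x_{j_0}$. Let $\cH'$ be the reduced inverse image of $\cH/H_{j_0}$ under $\psi$. It is smooth, of codimension $r$ in $A'$, and $\psi$ maps it onto $\cH/H_{j_0}$. Let $H'_i$ be its Frobenius kernels, and $z'_i$ the image of $z'$ in $A'/H'_i$.

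For some integer $b$ there is an isogeny $\chi:A\to A'^{(p^b)}$ with $\chi\psi=\Fr^b$. It maps $\cH/H_{j_0}$ into $\cH'^{(p^b)}$, and so it induces a homomorphism
$$G_{j_0+i}\longrightarrow(A'/H'_i)^{(p^b)},\qquad x_{j_0+i}\longmapsto\Fr^b(z'_i).$$
Thus the coordinates of $z'_i$ belong to $E$, and their $p^b$-th powers belong to $E_i$. By Lemma \ref{homog} a), the point $z'_i$ is rational over $E_{i-b}$, for every $i>b$.

Let $N$ be the space of invariant forms on $A'$ which vanish on $\Lie\cH'$. It has dimension $r$. For each $i\geq1$, every $\omega\in N$ is the pull-back of an invariant form on $A'/H'_i$. Hence $z'^*\omega\in\Omega_{i-b}$ for all $i>b$. So $z'^*$ maps $N$ injectively into $\Omega_\infty$, and $r\leq s$ by Lemma \ref{homog} b).
\end{proof}

\subsection{\bf Families of algebraic subgroups}\label{families}

\

In characteristic $0$, uniform statements are derived from the theorem of Ax by compactness (cf.~\cite{Zi}, \cite{Ki}). We do the same. The difference is that a family of nonconstant functions, such as $(u^{p^i})_i$, can have a constant limit.

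Let $k$ be an algebraically closed field of characteristic $p$, and $G$ a semiabelian variety over $k$. Let $I$ be a set with an ultrafilter; ``almost all'' refers to this ultrafilter. For $i\in I$, let $F_i\supset k$ be a separably closed field with a $p$-basis of $m$ elements, and let $P_i\in G(F_i)$.

The ultraproduct $F$ of the $F_i$ is separably closed, and the given $p$-bases define a $p$-basis $t$ of $F$. Its field of constants $C$ contains the ultrapower $k^*$ of $k$. The $P_i$ define a point $x\in G(F)$, which we call their \emph{limit}.

\begin{prop}\label{limit}
Suppose that $P_i\in G^{[r]}+G(k)$ for almost all $i$. Let $L\subset F$ be finitely generated over $C$, with $t_1,\dots,t_m\in L$ and $x\in G(L)$. There is a quotient $\pi:G\to\overline G$ such that
$$\pi(x)\in\overline G(C),\qquad\dim\overline G\geq r+m-\td(L/C).$$
\end{prop}

\begin{proof}
Write $P_i\in H^{(i)}+G(k)$, with $H^{(i)}$ smooth, connected and of codimension $\geq r$. Then $\delta(P_i)$ lies in $H^{(i)}$.

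For fixed $j$, the $j$-th Frobenius kernels of the $H^{(i)}$ are defined by ideals of one finite dimensional $k$-algebra, namely that of $\ker\Fr^j$. Their ultraproduct defines a subgroup scheme $H_j$ over $k^*$. By \L o\'s's theorem we have $H_j=H_{j+1}\cap\ker\Fr^j$ and $\dim\Lie H_1\leq\dim G-r$, and $\delta(x)$ modulo $I_j$ lies in $H_j$.

So the union of the $H_j$ is a formal subgroup of dimension $\leq\dim G-r$ which contains $\delta(x)$. We take $\overline G=G/G'$, where $G'$ is given by Theorem \ref{ax}. It is defined over $k$ because $G$ is semiabelian.
\end{proof}

In the applications, $F_i$ is the separable closure of a field generated over $k$ by a list of elements of fixed length. We always take the $p$-basis from this list, at the same positions for almost all $i$. Then $t$ is a part of the limit of the list.

\section{\bf Application to unlikely intersections}\label{sec3}

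Throughout this section $k$ is algebraically closed of characteristic $p$.

\subsection{\bf Anomalous subvarieties}

\

Let $V$ be a subvariety of a semiabelian variety $G$, both defined over $k$. As in \cite{BMZ1}, a subvariety $Y\subset V$ is called \emph{anomalous} if it lies in a coset of codimension $r$, with $\dim Y>\max(0,\dim V-r)$. In characteristic $0$, the next theorem is proved in \cite{BMZ1} for tori and in \cite{Re} for abelian varieties; see also \cite{Ki}.

\begin{thm}\label{anom}
The union of the anomalous subvarieties of $V$ is Zariski closed. It equals $V$ if and only if there is a quotient $\pi:G\to\overline G$ with $\dim\pi(V)<\min(\dim V,\dim\overline G)$.
\end{thm}

\begin{proof}
Let $Z$ be an irreducible component of the closure of this union, and $I$ the set of anomalous subvarieties contained in $Z$. Their union is dense in $Z$. So there is an ultrafilter on $I$ such that, for each proper closed subset $Z'$ of $Z$, we have $Y\not\subset Z'$ for almost all $Y$. The integers $m=\dim Y$ and $r$ are the same for almost all $Y$.

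Take for $F_Y$ the separable closure of $k(Y)$, and for $P_Y$ the generic point of $Y$. The limit $x$ has locus $Z$ over $k$. Apply Proposition \ref{limit} with $L=C(x)$. As $\pi(x)$ is constant, the generic fibre of $\pi|_Z$ has dimension at least
$$\td(L/C)\geq\max(m,\ r+m-\dim\overline G)>\max(0,\ \dim V-\dim\overline G).$$
Every component of every nonempty fibre of $\pi|_Z$ has at least this dimension, so it is anomalous. These components cover $Z$, which proves the first assertion.

If $Z=V$, the inequality reads $\dim\pi(V)<\min(\dim V,\dim\overline G)$. Conversely, for such a $\pi$ all the components of the fibres of $\pi|_V$ are anomalous.
\end{proof}

\subsection{\bf Subvarieties of arbitrary dimension}

\

Now $G$ is still defined over $k$, while $V$ is defined over a finitely generated extension $K$ of $k$.

\begin{thm}\label{general}
Suppose that a subset $\Sigma$ of $V(\Kb)\cap\bigl(G^{[\dim V+1]}+G(k)\bigr)$ is Zariski dense in $V$.

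a) There are a quotient $\pi:G\to\overline G$ and a subvariety $W\neq\overline G$ defined over $k$, such that $\pi(V)\subset W$ and $\dim W\leq\dim V$.

b) If $\Sigma\subset V(\Ks)$, we can take $W=\pi(V)$.
\end{thm}

\begin{proof}
a) Put $m=\td(K/k)$. Choose an ultrafilter on $\Sigma$ for which each proper closed subset of $V$ misses almost all $P\in\Sigma$. Let $F_P$ be the separable closure of $K(P)$. The field $K$ embeds diagonally in $F$, and the limit $x$ of the points $P$ is a generic point of $V$ over $K$.

Let $L$ be the compositum of $C$ and $K(x)$, and let $\pi$ be given by Proposition \ref{limit}. Let $W$ be the locus of $\pi(x)$ over $k$. It contains $\pi(V)$. The field $k(\pi(x))$ has transcendence degree $\dim W$ over $k$, and it lies in both $C$ and $K(x)$. Hence
$$m\leq\td(L/C)\leq m+\dim V-\dim W .$$
This gives $\dim W\leq\dim V$, and also
$$\dim\overline G\geq\dim V+1+m-\td(L/C)\geq\dim W+1 .$$

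b) Here $F_P=\Ks$ for every $P$, and we can take for $t$ a $p$-basis of $K$. It is algebraically independent over $C$. So $K$ and $C$ are algebraically independent over $k$, and
$$\dim\pi(V)=\td\bigl(K(\pi(x))/K\bigr)=\td\bigl(k(\pi(x))/k\bigr)=\dim W.\qedhere$$
\end{proof}

\begin{cor}\label{masser}
Let $V\subset\Gm^n$ be a subvariety defined over $\K$ which satisfies {\rm(M)}. Then $V\cap(\Gm^n)^{[\dim V+1]}$ is not Zariski dense in $V$. In particular, Masser's conjecture holds for every $n$.
\end{cor}

\begin{proof}
Take $k=\Fb$, and let $K$ be a finitely generated field of definition of $V$ over $k$. The intersection of $V$ with an algebraic subgroup is defined over $K$, so its $\Kb$-points are dense in it. If the conclusion fails, Theorem \ref{general} a) therefore applies.

Choose $\dim W+1$ independent characters of $\overline G$. They are algebraically dependent over $\Fb$ on $W$. So their pull-backs are algebraically dependent over $\F_p$ on $V$. Since $\dim W\leq\dim V<n$, we can complete them to $\dim V+1$ independent monomials. This contradicts (M).
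\end{proof}

\subsection{\bf A necessary and sufficient condition for curves}

\

For a curve $X$, the quotient given by Theorem \ref{general} a) may contract $X$ to a transcendental point of a curve $W$. This occurs when the points of $\Sigma$ are more and more inseparable. We will then extract roots of the constants of the problem, and apply Proposition \ref{limit} again. Two lemmas are needed.

\begin{lem}\label{slice}
Let $K_0$ be finitely generated and not algebraic over $\Fb$. In some extension of $\overline{K_0}$ there is an algebraically closed field $k$ such that $k\cap\overline{K_0}=\Fb$ and $\td(kK_0/k)=1$.
\end{lem}

\begin{proof}
Let $a_1,\dots,a_e$ be a transcendence basis of $K_0$, and let $u_1,\dots,u_{e-1}$ be indeterminates over $\overline{K_0}$. Let $k$ be the algebraic closure of the field generated by the $u_l$ and the $a_l+u_la_e$, $l<e$. Then $\td(kK_0/k)=1$, and the locus of $a=(a_1,\dots,a_e)$ over $k$ is a line of direction $(-u,1)$.

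Suppose that $z\in k\cap\overline{K_0}$ is transcendental over $\Fb$. There is a nonzero polynomial $Q$ over $\Fb(z)$ with $Q(a)=0$. It vanishes on the whole line, so its homogeneous part of highest degree vanishes at $(-u,1)$. This is impossible, as its coefficients lie in $\overline{K_0}$.
\end{proof}

{\it The rank of a point}

Let $B$ be a semiabelian variety over $\Fb$, and $K$ an extension of $k$. The group $M(B)=B(\Kb)/B(k)$ is a $\Q$-vector space. For $z\in M(B)$, let $\rk z$ be the least dimension of an algebraic subgroup $B'$ such that $z\in B'+B(k)$. For two such points, put $\rk(z\mid z')=\rk(z,z')-\rk z'$.

\begin{lem}\label{rank}
a) The rank is invariant under isogenies, and $\rk(z\mid z',z'')\leq\rk(z\mid z')$.

b) If $z_n\to z$ in a finite dimensional subspace of $M(B)$, for the real topology, then $\rk z\leq\rk z_n$ for $n$ large.
\end{lem}

\begin{proof}
Up to isogeny, $B$ is a product of simple groups $S$, each being $\Gm$ or a simple abelian variety. Let $\nu_S(z)$ be the rank of the $\Q$-linear map $\Hom(B,S)\otimes\Q\to M(S)$, $f\mapsto f(z)$. Summing over the isogeny classes, we have
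$$\rk z=\sum_S\frac{\dim S}{\dim_\Q(\End S\otimes\Q)}\,\nu_S(z).$$
For a pair $(z,z')$, the image of the linear map is the sum of the images for $z$ and for $z'$. This gives a). The map depends linearly on $z$, which gives b).
\end{proof}

We come to the main result.

\begin{thm}\label{main}
Let $G$ be a semiabelian variety over $\Fb$. Let $X\subset G$ be a curve defined over $\K$, which lies in no proper algebraic subgroup. The following conditions are equivalent:

(i) $X\cap G^{[2]}$ is infinite;

(ii) there is a quotient $\pi:G\to\overline G$, with $\dim\overline G\geq2$, such that $\pi(X)$ is a curve defined over $\Fb$.
\end{thm}

\begin{proof}
If (ii) holds, $\pi(X)$ has infinitely many torsion points, and their inverse images lie in $G^{[2]}$. Conversely, assume (i).

\smallskip
a) \emph{Reductions.} Let $K_0$ be a finitely generated field of definition of $X$ over $\Fb$. If $K_0=\Fb$, take $\pi={\rm id}$. Otherwise let $k$ be given by Lemma \ref{slice}, and put $K=kK_0$. A variety defined over both $k$ and $\overline{K_0}$ is defined over $\Fb$. In particular no nonzero quotient maps $X$ to a $k$-point, since this point would be torsion. It therefore suffices to find a quotient of dimension $\geq2$ in which the image of $X$ is defined over $k$.

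After an isogeny, we have $G=G_1\times G_0$ and $X=X_1\times\{\gamma_0\}$, where $X_1$ lies in no proper coset of $G_1$ and $\rk\gamma_0=\dim G_0$. Let $\Sigma$ be the infinite set of $P\in X_1$ with $(P,\gamma_0)\in G^{[2]}$. As $X$ meets each proper subgroup in a finite set, $\Sigma\subset X_1(\Kb)$. We have
\begin{equation}\label{two}
\rk(P,\gamma_0)\leq\dim G_1+\dim G_0-2,\qquad P\in\Sigma .
\end{equation}
Fix a nonprincipal ultrafilter on $\Sigma$.

For any semiabelian variety $B$ over $\Fb$ and any $\gamma\in B(\Kb)$, the integer $\rk(P\mid\gamma)$ is the same for almost all $P$. Choose $(B,\gamma)$ for which it is minimal, and denote it by $\dim G_1-\rho$. By (\ref{two}), $\rho\geq2$. After translating $\gamma$ by a $k$-point and shrinking $B$, we have $\rk\gamma=\dim B$. Replace $K$ by a finite extension over which $\gamma$ is rational.

Since $\td(K/k)=1$, the separable closure of $K(P)$ is $F_P=(\Ks)^{1/p^{e_P}}$ for some $e_P\geq0$. Suppose that $e_P$ is bounded for almost all $P$. After a finite extension of $K$, Theorem \ref{general} b) gives a quotient such that $\pi(X)\neq\overline G$ and $\pi(X)$ is defined over $k$. This image is not a point, so $\dim\overline G\geq2$ and we are done. From now on, $e_P\to\infty$ along the ultrafilter.

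\smallskip
b) \emph{Roots of $\gamma$.} Let $\F_q$ be a field of definition of $B$ and of all its connected subgroups. Let $\Phi$ be the corresponding Frobenius endomorphism. After a finite purely inseparable extension of $K$, we have $p^{e_P}=q^{n_P}$, with $n_P$ an integer, for almost all $P$. Put
$$\gamma_P=\Phi^{-n_P}(\gamma)\in B(F_P).$$
Let $(x,y)\in(G_1\times B)(F)$ be the limit of the points $(P,\gamma_P)$. Since $e_P\to\infty$, we have $K\subset C$, and the $p$-basis $t$ is a coordinate of $x$. We claim that $x$ generates $G_1$, that $y$ generates $B$, and that each lies on a curve defined over $C$ (or $B=0$).

The point $x$ is not constant and lies on $X_1$, which is defined over $C$. So its locus over $C$ is $X_1$, and it generates $G_1$.

Let $D$ be the locus of $\gamma$ over $k$. It has dimension at most $1$. The locus $D_P$ of $\gamma_P$ over $k$ is obtained by applying $a\mapsto a^{1/q^{n_P}}$ to the equations of $D$. These automorphisms define an embedding $k\to k^*$, and $y$ lies on the base change $D^*$ of $D$ by this embedding.

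Let $\overline B$ be the quotient of $B$ by a proper connected subgroup. The image of $\gamma$ in $\overline B$ has a coordinate $f\in K\setminus k$, in a chart defined over $\F_q$. For some $j$, we have $f\notin(\Ks)^{p^j}$. The corresponding coordinate of the image of $\gamma_P$ is $f^{1/q^{n_P}}$, which is not in $F_P^{p^j}$. So the image of $y$ is not constant. This proves the claim.

\smallskip
c) \emph{A quotient of $X_1$ is a translate of a curve over $k$.} We have
$$\rk(P,\gamma_P)=\rk(P,\gamma)=\dim G_1+\dim B-\rho .$$
Apply Proposition \ref{limit} to $G_1\times B$, with $m=1$ and $L=C(x,y)$. It gives a quotient $(g,b)\mapsto\varphi(g)-\psi(b)$ onto a group $A$, such that
$$c^*:=\varphi(x)-\psi(y)\in A(C),\qquad\dim A\geq\rho+1-\td(L/C)\geq\rho-1\geq1 .$$
Modulo $\varphi(G_1)$ the point $\psi(y)$ is constant, and modulo $\psi(B)$ the point $\varphi(x)$ is constant. By b), both $\varphi$ and $\psi$ are therefore surjective. In particular $\varphi(x)$ is not constant, so $x$ is algebraic over $C(y)$. Hence $\td(L/C)=1$, and
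\begin{equation}\label{dimA}
\dim A\geq\rho\geq2 .
\end{equation}

The curves $Y=\varphi(X_1)$ and $c^*+\psi(D^*)$ are defined over $C$ and share the nonconstant point $\varphi(x)$. So they are equal. Put $c_P=\varphi(P)-\psi(\gamma_P)$. By \L o\'s's theorem, $c_P+\psi(D_P)\subset Y$ for almost all $P$. Now $\psi(D_P)$ is a curve over $k$ which lies in no proper coset of $A$. Thus $Y=c_P+\psi(D_P)$, and $Y$ has a finite stabilizer by (\ref{dimA}).

For two such points $P,P'$, the translations which take $\psi(D_P)$ to $\psi(D_{P'})$ form a finite set defined over $k$. Hence $c_P-c_{P'}\in A(k)$. Let $c\in A(\Kb)$ be one of the $c_P$. Then $Y-c$ is defined over $k$ and, for almost all $P$,
\begin{equation}\label{orbit}
\varphi(P)=c+\psi\bigl(\Phi^{-n_P}\gamma\bigr)\quad\text{in }M(A).
\end{equation}

\smallskip
d) \emph{Removing the translation.} We use in turn Lemma \ref{rank} a), (\ref{orbit}), the minimality in the choice of $\gamma$, and (\ref{dimA}). For almost all $P$,
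\begin{align*}
\rk(P\mid\varphi(P),\gamma_0)&\geq\rk(P\mid\varphi(P),\gamma_0,\gamma,c)=\rk(P\mid\gamma_0,\gamma,c)\\
&\geq\dim G_1-\rho\geq\dim G_1-\dim A .
\end{align*}
Subtracting this from (\ref{two}), we obtain
$$\rk(\varphi(P),\gamma_0)\leq\dim A+\dim G_0-2 .$$
The endomorphism $\Phi$ satisfies a polynomial equation over $\Q$ whose complex roots have modulus $q$ or $\sqrt q$. So $\Phi^{-n}\gamma\to0$ in the finite dimensional subspace $\Q[\Phi]\gamma$ of $M(B)$. By (\ref{orbit}) and Lemma \ref{rank} b),
$$\rk(c,\gamma_0)\leq\dim A+\dim G_0-2 .$$
Therefore some quotient $\lambda$ of $A\times G_0$, of dimension $\geq2$, sends $(c,\gamma_0)$ to a $k$-point. For $\pi=\lambda\circ(\varphi\times{\rm id})$, the image
$$\pi(X)=\lambda\bigl((Y-c)\times\{0\}\bigr)+\lambda(c,\gamma_0)$$
is defined over $k$, as required.
\end{proof}

{\bf Example 1: subgroups of finite rank}

Theorem \ref{main} combines unlikely intersections with the Mordell--Lang problem. The intersection with $\Gamma$ alone was described by D.~Ghioca and R.~Moosa \cite{GM}, for subvarieties of any dimension.

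\begin{cor}
Let $G$ be as in Theorem \ref{main}, and let $\Gamma\subset G(\K)$ be a subgroup of finite rank. Let $X$ be a curve which lies in no proper coset. If $X\cap(\Gamma+G^{[2]})$ is infinite, the image of $X$ in some quotient of dimension $\geq2$ is a translate of a curve defined over $\Fb$.
\end{cor}

\begin{proof}
Take a maximal independent family in $\Gamma$, viewed as a point of a power of $G$. A nonzero multiple $\gamma$ of this point generates a dense subgroup of a connected group $B$. Every element of $\Gamma$ has a nonzero multiple of the form $f(\gamma)$, with $f\in\Hom(B,G)$. Hence $X\times\{\gamma\}$ meets $(G\times B)^{[2]}$ in an infinite set. It lies in no proper algebraic subgroup.

Theorem \ref{main} gives a quotient $\varphi+\psi$ of $G\times B$, of dimension $\geq2$, such that $\varphi(X)+\psi(\gamma)$ is a curve over $\Fb$. Modulo $\varphi(G)$ the point $\psi(\gamma)$ is torsion, so $\varphi$ is surjective.
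\end{proof}

{\bf Example 2: a surface}

The separability assumption in Theorem \ref{general} b) cannot be dropped. Let $t$ be transcendental, let $h=p+1$, and let $V\subset\Gm^5$ be the surface over $\F_p(t)$ parametrized by
$$(u,v)\longmapsto(u,\ t,\ v,\ 1+u+t^h,\ 1+t+v^h).$$
For every power $q$ of $p$, the point $(u,v)=(t^{1/q},t^q)$ satisfies $x_1^q=x_2$, $x_2^q=x_3$ and $x_4^q=x_5$. These points are dense in $V$. Indeed, finitely many distinct monomials in $t,u,v$ give distinct powers of $t$ for $q$ large.

However, no image $\pi(V)\neq\overline G$ is defined over $\Fb$. To see this, write $V=\gamma\cdot V_0$, where $V_0=\{(u,1,v,1+u,1+v^h)\}$ and
$$\gamma=\bigl(1+t^h,\ t,\ (1+t)^{1/h},\ 1+t^h,\ 1+t\bigr).$$
Given such a $\pi$, we may assume that $\pi(V)$ has a finite stabilizer, by passing to a further quotient. The point $\pi(\gamma)$ translates $\pi(V_0)$ to $\pi(V)$, so it is defined over $\Fb$. As $t$, $1+t$, $1+t^h$ are multiplicatively independent, the characters of $\overline G$ pull back to monomials in $x_1/x_4$ and $x_3^h/x_5$. These two functions are algebraically independent on $V$. Hence $\pi(V)=\overline G$, a contradiction.

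Thus new exceptions appear in dimension $\geq2$. There we have the necessary condition of Theorem \ref{general} a), but not a complete classification.

\section{\bf Appendix: $p$-bases and group schemes}

The following facts are classical. For group schemes and formal groups, see \cite{DG} and \cite{Di}.

\medskip
{\it $p$-bases}

A family $t=(t_1,\dots,t_m)$ is a $p$-basis of $F$ if the monomials $t^\alpha$, $0\leq\alpha_l<p$, form a basis of $F$ over $F^p$. Those with $\alpha_l<p^j$ then form a basis over $F^{p^j}$. In particular $t$ is algebraically independent over $\bigcap_jF^{p^j}$. A $p$-basis remains one in a separable algebraic extension.

For each $j$ there is a unique $F^{p^j}$-algebra homomorphism $F\to F[T]/I_j$ which sends $t_l$ to $t_l+T_l$. Their limit is the Taylor expansion $\tau$. We have $\tau(f)\equiv f$ modulo $I_j$ if and only if $f\in F^{p^j}$.

Let $E$ be finitely generated over a perfect field $C$, of transcendence degree $d$. Then $[E:E^p]=p^d$, and every system of generators contains a $p$-basis. Elements of $E$ are $p$-independent if and only if their differentials are linearly independent in $\Omega_{E/C}$.

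\medskip
{\it Frobenius kernels}

Let $A$ be a smooth commutative algebraic group over a perfect field, and $\Fr:A\to A^{(p)}$ its Frobenius morphism. The subgroup schemes of $\ker\Fr$ correspond to the subspaces of $\Lie A$ stable under $\partial\mapsto\partial^p$. A subspace of dimension $a$ gives a subgroup of order $p^a$. Invariant forms are closed, and the Cartier operator $\mathcal C$ acts on them by $(\mathcal C\omega)(\partial)^p=\omega(\partial^p)$. It commutes with pull-backs.

By a formal subgroup of $A$ we mean a closed formal subgroup $\cH$ of its completion at the origin. The reduced part of $\cH$ is a smooth formal subgroup. If $\cH$ is smooth, with Frobenius kernels $H_j=\cH\cap\ker\Fr^j$, then $\cH/H_j$ is a smooth formal subgroup of $A/H_j$ of the same dimension. Its Frobenius kernels are the $H_{j+i}/H_j$.

\medskip
{\it Semiabelian varieties}

A semiabelian variety over an algebraically closed field acquires no new smooth connected subgroup over a larger field.

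The extensions of an abelian variety by $\Gm$ are classified by the points of its dual. Over $\Fb$ these points are torsion. So a semiabelian variety $B$ over $\Fb$ is isogenous to a product of copies of $\Gm$ and of simple abelian varieties. Each connected subgroup of $B$ is then a direct factor up to isogeny, hence the image of an endomorphism. As $\End B$ is finitely generated, all these subgroups are defined over one finite field.

\end{document}
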